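\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\hM}{{\widehat M}}
\newcommand{\hK}{{\widehat K}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Proof}{{\it Proof}\/. }
\newcommand{\QED}{ Q.E.D.\medskip}

\title{Differential Galois Groups of Irregular $A$-Hypergeometric Systems}
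\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the differential Galois group of an $A$-hypergeometric system of rank $N$
in any number of variables. For every indecomposable matrix $A$, regular or
irregular, we prove that this group contains $SL_N$ when the parameter avoids
finitely many families of parallel hyperplanes. For a large class of irregular
systems we then treat each non-resonant parameter. If the identity component is
irreducible, its derived group is $SL_N$, $Sp_N$ or $SO_N$, except possibly under
one explicit half-integrality condition, where $G_2$ does occur. The proofs rest
on contiguity, on formal solutions at infinity, and on the additive relations
between the critical values of a generic Laurent polynomial.
\end{abstract}

\tableofcontents

\section{Introduction}

The hypergeometric systems of Gel'fand, Kapranov and Zelevinsky \cite{gkz}
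include most classical hypergeometric equations, in one or several variables,
together with their confluent forms. Let $A$ be an integer $d\times n$ matrix whose
columns $a_1,\dots,a_n$ are distinct and generate $\ZZ^d$, and let $\beta\in\CC^d$.
The system $M_A(\beta)$ on $\CC^n$ is given by the operators
$\sum_j a_{ij}x_j\partial_j-\beta_i$, and $\partial^u-\partial^v$ for $Au=Av$.
It governs the integrals
$$\int e^{f}\,y^{-\beta}\,\frac{dy}{y},\qquad f=\sum_{j=1}^n x_jy^{a_j},\qquad
y\in T=(\CC^*)^d .$$
The parameter is {\it non-resonant} if $\beta+\ZZ^d$ meets the complex span of no
proper face of the cone $\RR_{\ge0}A$. The system is then irreducible, and its rank
$N$ is the normalized volume of $\Delta=\operatorname{conv}(0,a_1,\dots,a_n)$
\cite{Ado,SW12}.

Much is known about the local behavior of the irregular systems. Schulze and
Walther found their slopes \cite{SW08}, and Fern\'andez-Fern\'andez their Gevrey
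solutions \cite{Fer}. Castro-Jim\'enez, Fern\'andez-Fern\'andez, Koike and
Takayama \cite{CFKT} expanded solutions along curves $t^wx$ and summed some of the
resulting divergent series by Borel's method. This leads to the Stokes phenomenon,
and to the question of how large a group it generates. Monodromy, exponential tori
and Stokes matrices together generate the {\it differential Galois group}
$G\subset GL_N$, which controls all algebraic relations between the solutions
\cite{vdPS}. Monodromy alone is not enough: for generic $\beta$ it is reducible
once $\Delta$ has two facets avoiding the origin \cite{MH}.

For $n=d+1$ the system is an ordinary differential equation, and $G$ was computed
by Beukers and Heckman \cite{BH} in the regular case, and by Beukers, Brownawell
and Heckman \cite{BBH}, Duval and Mitschi \cite{DM} and Katz \cite{ESDE} in the
irregular case. For $n>d+1$ the closest results we know are Beukers' finiteness
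criterion for regular systems \cite{Beu}, computations for special families such as
Lauricella's $F_C$ \cite{GK}, and Katz's theorems on exponential sums in one
variable \cite{ESDE} or with many monomials \cite{MMP}. Here we consider general
$A$.

By a {\it face} we mean the set of columns lying on a face of $\RR_{\ge0}A$. Let
$F_0$ be the smallest face and $d_0$ its rank; $F_0$ is empty when $A$ is pointed.
A face $F$ is {\it critical} if $f_F=\sum_{j\in F}x_jy^{a_j}$ has a critical point
in $T$ for generic $x$. The face $F_0$ is always critical. If $F_0\ne A$, let $\cH$
be the set of vertices of the polyhedron of linear forms $h$ with $h(a_j)=0$ on
$F_0$ and $h(a_j)\ge1$ off $F_0$. For pointed $A$ these forms define the bounded
facets of $\operatorname{conv}(A)+\RR_{\ge0}A$.

\begin{definition}\label{def:main}\rm
The matrix $A$ is
\begin{itemize}
\item {\it indecomposable} if its columns cannot be split into two nonempty sets
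whose spans meet only in $0$;
\item {\it convenient} if $0$ is in the interior of $\Delta$, that is, $F_0=A$;
\item {\it odd} if every $u\in\ZZ^n$ with $Au=0$ has even coordinate sum;
\item {\it thick} if the face $A$ is critical and the columns outside each proper
critical face span $\QQ^d$.
\end{itemize}
The parameter $\beta$ is {\it half-resonant} if $F_0\neq A$ and
$h(\beta+\ZZ^d)\subset\frac{d-d_0}2+\ZZ$ for every $h\in\cH$.
\end{definition}

The second condition for thickness can fail only if $A$ lies in the union of a
facet of its cone and a linear hyperplane. Convenient matrices are thick. So are
the affine monomial curves with $n\ge2$, and the indecomposable irregular systems
with $n=d+1$.

We prove two results for indecomposable $A$.

\begin{enumerate}
\item[(I)] For every such $A$, the group $G$ contains $SL_N$ when $\beta$ avoids
the integer translates of finitely many hyperplanes (Theorem \ref{th:generic}).
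\item[(II)] Let $A$ be thick, and let $\beta$ be neither resonant nor
half-resonant. If $G^0$ is irreducible, its derived group is $SL_N$, $Sp_N$ or
$SO_N$, and it is $SL_N$ unless $A$ is odd (Theorems \ref{th:pointed} and
\ref{th:convenient}).
\end{enumerate}

A decomposable system is an external tensor product, and $G$ is the image of the
product of the groups of its factors. So (I) gives the generic derived group of
every $A$-hypergeometric system.

For example, take $A=(1,3,5,6)$, which is one of the examples in \cite{CFKT}. We
find $G\supset SL_6$ for all $\beta\notin\ZZ$. For $A=(1,7)$ we find $SL_7$ or
$SO_7$ unless $\beta\in\frac12\ZZ$, while the half-resonant value $\beta=-1/2$
gives Katz's equation with group $G_2$.

The main point in (II) is that the critical values of $f$ are weights of a torus in
$G$. In any irreducible representation other than a standard one, the weights form
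many parallelograms. We exhibit two weights which lie in too few of them.

The sections are arranged as follows. Section \ref{sec:general} describes the
formal structure at infinity, which is that of the modified system of \cite{CFKT}
for $w=(-1,\dots,-1)$. Section \ref{sec:generic} proves (I). Section
\ref{sec:pointed} proves (II) for matrices which are not convenient, using the
exponents of divergent $\Gamma$-series. These series are absent for convenient
matrices, and in Section \ref{sec:convenient} we replace them by a sequence of
degenerations of $f$. That section ends with an application to toric Fano
varieties.

Several ideas are borrowed. The use of exponential factors to produce a torus is
Gabber's \cite[Ch.~1]{ESDE}, and the use of the tensor square is Larsen's
\cite{MMP}. Forey, Fres\'an and Kowalski \cite{FFK} exploit the fact that a sum and
a product determine a pair of numbers. Big monodromy for generic characters, and
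the role of minuscule representations, appear for abelian varieties in
\cite{LS,JKLM}. Lemma \ref{lem:ears} is a linear form of the ear decomposition of
a strongly connected graph.

We do not obtain a complete classification. The hyperplanes in (I) come from
indicial equations and are not given in closed form. In (II) we do not decide in
general when $G^0$ is irreducible. Matrices which are not thick are covered only
by (I).

\section{Generalities on Galois groups and formal solutions}\label{sec:general}

\subsection{The Galois Lie algebra}

Put $K=\CC(x_1,\dots,x_n)$ and $L=\ker A\cap\ZZ^n$, and write $|u|$ for the sum of
the coordinates of a vector $u$. Consider
$$M_\beta=K[y^{\pm1}]\Big/\sum_{i=1}^d D_i\,K[y^{\pm1}],\qquad
D_i=y_i\partial_{y_i}+y_i\frac{\partial f}{\partial y_i}-\beta_i,$$
with the connection $\nabla_j=\partial_j+y^{a_j}$. For non-resonant $\beta$ this is
$K\otimes M_A(\beta)$. It is irreducible of dimension $N$ and is generated by the
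class of $1$ \cite{Ado,SW12}. Multiplication by $y^a$, $a\in\ZZ^d$, is an
isomorphism $M_\beta\to M_{\beta+a}$.

Since $M_\beta$ is irreducible, $G$ is reductive. Its Lie algebra corresponds to a
$\nabla$-stable Lie subalgebra $\fg\subset\End_K(M_\beta)$, the stabilizer of all
differential submodules of all tensor constructions on $M_\beta$ \cite{Katz82}.
After extension of scalars, $\fg$ acting on $M_\beta$ becomes isomorphic to
$\operatorname{Lie}G$ acting on the solutions or on their dual. We put
$\fg'=[\fg,\fg]$. When $G^0$ is irreducible, $\fg'$ is semisimple and absolutely
irreducible, and its normalizer consists of $\fg'$ and the scalars.

\subsection{Critical vectors}\label{sub:critical}

Let $y\in T(\bar K)$ be a critical point of $f_F$. The corresponding {\it critical
vector on} $F$ is $\ell\in\bar K^n$, with $\ell_j=x_jy^{a_j}$ for $j\in F$ and
$\ell_j=0$ otherwise. Thus $A\ell=0$, and $\ell^u=x^u$ for all $u\in L$ supported
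in $F$. The critical value is $|\ell|$, and $\ell_j=x_j\partial_j|\ell|$. Hence
critical vectors and critical values satisfy the same $\QQ$-linear relations.

We call $\ell$ {\it interior} if $F=A$. The variety of pairs $(x,y)$ with $y$
critical for $f$ is isomorphic to $T\times L_\CC$, so it is smooth and irreducible
of dimension $n$. Therefore interior critical vectors come from nondegenerate
critical points, they are conjugate over $K$, and each is a generic point of
$L_\CC$. If $\ell$ is interior, $-\ell$ is a critical vector exactly when $A$ is
odd.

Let $\hK=\bar K((z))$, with derivation $z\partial_z$, and embed $K$ in $\hK$ by
$x\mapsto x/z$. Put $\hM=\hK\otimes_KM_\beta$. For an integer combination $\gamma$
of critical vectors and $\rho\in\CC/\ZZ$, let
$E(\gamma,\rho)=\hK\,e^{|\gamma|/z}z^\rho$. For a differential module $W$ over
$\hK$, let $W[\gamma,\rho]$ be the largest submodule whose composition factors are
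all $E(\gamma,\rho)$. It is a canonical direct summand, and it is nonzero as soon
as $E(\gamma,\rho)$ is a composition factor of $W$ \cite[Ch.~3]{vdPS}.

\begin{proposition}\label{prop:formal}
Let $\beta$ be non-resonant. Then $\hM=\bigoplus_\ell V_\ell$, where $\ell$ runs
over the critical vectors and the slopes of $V_\ell\otimes E(-\ell,0)$ are less
than $1$. If $\ell$ is interior, then $V_\ell\simeq E(\ell,d/2)$.
\end{proposition}

\Proof Filter $\bar K[\NN A]$ by the degree in the $y^{a_j}$. The initial forms of
the $y_i\partial f/\partial y_i$ generate an ideal of finite codimension in the
graded ring \cite[\S3]{Ado}, and $zD_i-y_i\partial f/\partial y_i$ does not raise
the degree. So the $y^a$ with $a\in\NN A$ span a $\bar K[[z]]$-lattice in $\hM$.
Modulo $z$ it is a quotient of
$J=\bar K[\NN A]/(y_i\partial f/\partial y_i)_i$, and $z^2\partial_z$ acts on it as
multiplication by $-f$. The points of $\operatorname{Spec}J$ are the critical
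vectors, and $f$ separates them. The splitting lemma \cite[Ch.~3]{vdPS} gives the
decomposition.

The ring $J$ is reduced at an interior $\ell$, so $\dim V_\ell\le1$. The stationary
phase expansion of $\int g\,e^{f/z}y^{-\beta}dy/y$ at the critical point gives a
nonzero morphism $\hM\to E(\ell,d/2)$.\QED

\section{On the Galois group for generic parameters}\label{sec:generic}

\begin{theorem}\label{th:generic}
Let $A$ be indecomposable. There are finitely many pairs $(\mu_i,c_i)$, with
$0\ne\mu_i\in\ZZ^d$ and $c_i\in\CC$, such that $G\supset SL_N$ whenever
$\mu_i\cdot\beta+c_i\notin\ZZ$ for all $i$.
\end{theorem}

Non-resonance is a condition of this form, and we assume it from now on. We may
also assume $N\ge2$.

\subsection{Contiguity and the tensor square}

\begin{lemma}\label{lem:finite}
There is a finite set of nonzero rational linear forms with the following
property. If the image of $G$ in $PGL_N$ has finite order $o$, then
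$o\,\mu(\beta)\in\ZZ$ for one of these forms $\mu$.
\end{lemma}

\Proof Suppose first that the faces of $\Delta$ avoiding $0$ have a regular
triangulation by columns of $A$ with two maximal simplices $\sigma\ne\tau$. Take
for the forms the coordinates of $v=A_\sigma^{-1}\beta$ and
$v'=A_\tau^{-1}\beta$; we may assume that none is an integer. Extend $v$ and $v'$
by zero. The $\Gamma$-series with these exponents are nonzero solutions, and they
converge on a common domain which is stable under rotations of the coordinates
\cite{Fer}, \cite[\S2.1]{MH}. For $j\in\sigma\setminus\tau$, a full turn of $x_j$
multiplies them by $e^{2\pi iv_j}$ and by $1$. Hence $ov_j\in\ZZ$.

Otherwise $\Delta$ is a simplex with vertex $0$, and the opposite facet contains no
columns but its vertices. The singular locus then lies in the coordinate
hyperplanes \cite[\S3]{Ado}, so the monodromy group is abelian. A finite
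differential Galois group equals the monodromy group. Applying this to
$\End(M_\beta)$, we see that $G$ lies in the group generated by monodromy and
scalars. So $G$ is abelian, which contradicts irreducibility.\QED

Now regard $\beta$ as a vector of indeterminates, and let $\bM$ be the resulting
module over $K(\beta)$. It carries the contiguity operators
$\tau^ag(\beta,y)=y^ag(\beta-a,y)$, $a\in\ZZ^d$, which commute with $\nabla$. The
field $\overline{\CC(\beta)}$ is abstractly isomorphic to $\CC$. So $\bM$ has
dimension $N$ and is absolutely irreducible, and by Lemma \ref{lem:finite} its
Galois group is infinite modulo scalars.

\begin{proposition}\label{prop:square}
The horizontal endomorphisms of $\bM\otimes\bM$ form a space of dimension $2$ over
$\CC(\beta)$.
\end{proposition}

\Proof Let $\mathcal N$ be the quotient of $\CC[x,\beta][y^{\pm1},y'^{\pm1}]$ by
the images of the $D_i$ and of their copies in the variables $y'$. It is a module
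over the ring generated by $x,\beta,\nabla,\tau$. This is the ring of differential
operators on $\CC^n\times T$, with coordinates $\eta_j=\nabla_j$ and $t^a=\tau^a$,
where $x_j=-\partial_{\eta_j}$ and $\beta_i=t_i\partial_{t_i}$. Its presentation
identifies $\mathcal N$ with the direct image of the structure sheaf under
$$\pi:T\times T\longrightarrow\CC^n\times T,\qquad
(y,y')\longmapsto\big((y^{a_j}+y'^{a_j})_j,\ yy'\big).$$

The numbers $y^{a_j}$ and $y'^{a_j}$ are the roots of $Z^2-\eta_jZ+t^{a_j}$, whose
constant term is a unit. So $\pi$ is finite. Suppose
$\pi(y_1,y_1')=\pi(y,y')$. Then $y_1^{a_j}=y^{a_j}$ for $j$ in some set $I$, and
$y_1^{a_j}=y'^{a_j}$ for $j\notin I$. If $I$ and its complement are nonempty, the
lattices they generate share a vector $a\ne0$, and $y^a=y'^a$. Thus the general
fiber of $\pi$ is $\{(y,y'),(y',y)\}$.

The direct image of the constant sheaf under a finite map from a smooth variety is
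the intermediate extension of its generic local system. So $\mathcal N$ is a direct
sum of two simple modules. Inverting the nonzero elements of $\CC[x,\beta]$ turns
$\mathcal N$ into $\bM\otimes\bM$, and turns a simple module into a simple or zero
one. Hence $\Sym^2\bM$ and $\Lambda^2\bM$ are simple for $(\nabla,\tau)$. Their
dimensions differ, so the $(\nabla,\tau)$-endomorphisms of $\bM\otimes\bM$ form a
space of dimension $2$ over $\CC$. By duality the same holds for
$\bM\otimes\bM^\vee=\End(\bM)$.

Over $\overline{\CC(\beta)}$, the Lie algebra $\fg$ of $\bM$ is stable under all
semilinear automorphisms commuting with $\nabla$. So it descends to $K(\beta)$ and
is stable under $\tau$. Let $\bar\fg$ be its projection to $\mathfrak{sl}(\bM)$. It
is nonzero, and the trace form is nondegenerate on it because the group is
reductive. We obtain a $(\nabla,\tau)$-stable decomposition of $\End(\bM)$ into the
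scalars, $\bar\fg$, and an orthogonal complement. The complement must vanish. So
the Galois group of $\bM$ contains $SL_N$, and the statement follows.\QED

\subsection{Specialization of the parameter}

{\it Proof of Theorem \ref{th:generic}}\/. Choose a basis of $\bM$ consisting of
monomials and containing $1$. For non-resonant $\beta$ outside a proper algebraic
set, the connection matrices specialize. The same monomials then span a submodule
of $M_\beta$ containing $1$, so they form a basis.

Put $\bE=\End(\bM\otimes\bM)$, with the induced basis. For each $j$ and each
coordinate $\epsilon\in\bE^\vee$, let
$P_{j,\epsilon}\in\CC[x,\beta]\langle\partial_j\rangle$ be an operator of least
order annihilating $\epsilon$. We view it as an ordinary differential operator in
$x_j$ over $C=\overline{\CC(\beta,x_i:i\ne j)}$.

{\it The roots of its indicial polynomials are affine in $\beta$.} Let
$\mathcal X\subset C/\ZZ$ be the finite set of exponents of the regular composition
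factors of the formal modules of $\bE^\vee$, at all points of ${\mathbb P}^1(C)$.
It contains the class of every such root $\rho$. Because of $\tau$, the set
$\mathcal X$ is stable under all automorphisms of $C$ which fix the $x_i$ and
translate $\beta$ by an element of $\ZZ^d$. Thus $\partial\rho/\partial\beta_k$ has
a finite orbit under these automorphisms. The symmetric functions of the orbit are
rational and periodic in $\beta$, hence independent of $\beta$. So
$\rho=\mu\cdot\beta+c$ with $\mu$ and $c$ independent of $\beta$. Since
$\mathcal X$ is finite, $\mu\in\QQ^d$.

{\it The conditions on $\beta$.} For each root with $\mu\neq0$ and $c\in\CC$, we
require that $\mu\cdot(\beta+a)+c\notin\ZZ$ for all $a\in\ZZ^d$. Clearing
denominators gives a sufficient condition of the stated form. The roots with
$c\notin\CC$ never specialize to integers.

Let $\beta$ satisfy these conditions, and take $\beta'\in\beta+\ZZ^d$ outside a
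proper algebraic set, so that the singular points and indicial polynomials of the
$P_{j,\epsilon}$ specialize. The integer roots at $\beta'$ are then among the
finitely many constant roots. The coordinates of a horizontal endomorphism of
$M_{\beta'}\otimes M_{\beta'}$ are rational solutions of the specialized operators.
So they have the form $p/q^B$, where $q$ is the product of the leading coefficients
of the $P_{j,\epsilon}$, and $B$ and $\deg p$ are bounded independently of
$\beta'$.

Horizontality is now a linear system of fixed size in the coefficients of the $p$,
depending rationally on $\beta'$. By Proposition \ref{prop:square}, its solution
space has dimension at most $2$ for $\beta'$ outside another proper algebraic set.
The set $\beta+\ZZ^d$ is Zariski dense and $M_{\beta'}\simeq M_\beta$. We conclude
that $M_\beta\otimes M_\beta$ has exactly two independent endomorphisms.
Equivalently, $G$ acts irreducibly on $\mathfrak{sl}_N$.

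Hence either $G\supset SL_N$, or $\widetilde G=(\CC^*G)\cap SL_N$ is finite. In the
second case Jordan's theorem gives a normal abelian subgroup of $\widetilde G$ whose
index is bounded in terms of $N$. Its linear span is commutative and stable under
$G$, so it consists of scalars. The order $o$ in Lemma \ref{lem:finite} is
therefore bounded, and finitely many further conditions exclude this case.\QED

\begin{corollary}\label{cor:independence}
Suppose that $N\ge2$ and that $G$ contains $SL_N$ or $Sp_N$. Let $\phi\neq0$ be a
solution of $M_A(\beta)$ in a differential integral domain containing $K$, for
instance a Gevrey series or its Borel sum. Then $\phi$ and its derivatives generate
a field of transcendence degree $N$ over $K$.
\end{corollary}

\Proof The relations between these elements form a prime differential ideal of
$\Sym(M_\beta)$. It corresponds to a nonempty $G$-stable closed subset of the
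solution space other than $\{0\}$. Since $G$ is transitive on nonzero vectors, the
ideal is zero.\QED

\section{Divergent series and the Galois group}\label{sec:pointed}

In this section $A$ is indecomposable, thick and not convenient, and $\beta$ is
non-resonant.

\begin{theorem}\label{th:pointed}
Suppose that $\beta$ is not half-resonant, or that two columns outside $F_0$ have
the form $a$ and $2a$. If $G^0$ is irreducible, its derived group is $SL_N$, $Sp_N$
or $SO_N$. It is $SL_N$ unless $A$ is odd.
\end{theorem}

We first construct formal solutions attached to the face $F_0$. For pointed $A$
and very generic $\beta$ they are the Gevrey series of \cite[\S6]{CFKT}.

\begin{lemma}\label{lem:series}
Let $\ell_0$ be a critical vector on $F_0$, let $h\in\cH$ and let $a\in\ZZ^d$. Then
$\hM[\ell_0,\,d_0/2-h(\beta+a)]\ne0$.
\end{lemma}

\Proof Choose a set $\sigma$ of $d-d_0$ columns, independent modulo $F_0$, on which
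$h=1$. Choose $v\in\CC^n$, vanishing on $F_0$ and with integer entries off
$\sigma$, such that $Av-\beta\in\CC F_0$. Then
$|v|\equiv h(\beta)-\sum_{j\notin\sigma}v_jh(a_j)$ modulo $\ZZ$, so we can arrange
that $|v|\equiv h(\beta+a)$.

Let $\mathcal G(g)$ be the stationary phase expansion of
$\int g\,e^{f_{F_0}/z}dy/y$ at a critical point giving $\ell_0$, on the torus with
character lattice $\ZZ^d\cap\RR F_0$. If $F_0$ is empty, $\mathcal G(1)=1$. For
$b\in\ZZ^d$ put
$$\Phi(y^b)=\sum_m\frac{(x/z)^m}{\prod_j\Gamma(m_j+1)}\,
\mathcal G\big(y^{\,b+Am-\beta}\big),$$
summed over the $m\in v+\ZZ^n$ which vanish on $F_0$ and satisfy
$b+Am-\beta\in\CC F_0$.

Only terms with $m_j\ge0$ off $\sigma$ are nonzero. For these,
$$|m|=h(\beta-b)-\sum_{j\notin\sigma\cup F_0}m_j\,(h(a_j)-1)$$
has real part bounded above. So $\Phi(y^b)$ is
$e^{|\ell_0|/z}z^{d_0/2-|v|}$ times a Laurent series in $z$. Its coefficients are
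formal power series in the $x_j$, $j\notin\sigma\cup F_0$, and we embed them,
together with $\bar K$, in a larger field of constants.

For $j\notin F_0$, the series $(x_j/z)\Phi(y^{b+a_j})$ is obtained from $\Phi(y^b)$
by multiplying the term of index $m$ by $m_j$. Together with integration by parts
in $\mathcal G$, this shows that $\Phi$ is horizontal and kills the images of the
$D_i$. Finally, take $m\in v+\NN^n$ vanishing on $F_0$, with its other entries of
positive real part, and $b=-A(m-v)$. Then $x^m$ occurs in $\Phi(y^b)$, so
$\Phi\ne0$. Thus $E(\ell_0,d_0/2-|v|)$ is a quotient of $\hM$ after extension of
the constants, which proves the lemma.\QED

\begin{lemma}\label{lem:threeterm}
Let $\ell$ be interior, let $\ell_0$ be on $F_0$, and suppose that
$\ell+\epsilon\ell_0=\ell'+\epsilon\ell''$ with $\epsilon=\pm1$ and $\ell',\ell''$
critical vectors. Then either
$\{\ell',\epsilon\ell''\}=\{\ell,\epsilon\ell_0\}$, or both $\ell'$ and $\ell''$
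are interior. The second case is impossible if two columns outside $F_0$ have the
form $a$ and $2a$.
\end{lemma}

\Proof Every face contains $F_0$. If $\ell'$ and $\ell''$ were both on proper
faces, these faces would cover $A$. The columns outside the first would lie in the
second and could not span $\QQ^d$.

Suppose that exactly one of them is interior. Then that one among $\ell'$ and
$\epsilon\ell''$ agrees with $\ell$ outside a proper critical face, hence on a
spanning set of columns. So the two critical points differ by a torsion point $t$
of $T$. The constant diagonal matrix $(t^{a_j})_j$ sends a generic point of $L_\CC$
into $L_\CC$, so it preserves $L_\CC$. As $A$ is indecomposable, it is scalar.
Therefore the two vectors agree everywhere.

If both are interior, the columns $a$ and $2a$ give
$1=s+\epsilon s'=s^2+\epsilon s'^2$ with $ss'\ne0$. This has no solution.\QED

{\it Proof of Theorem \ref{th:pointed}}\/. Fix an interior $\ell$, a generator $v$
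of $V_\ell$, and a critical vector $\ell_0$ on $F_0$. By Lemma \ref{lem:series} we
can choose $\rho$ with $U=\hM[\ell_0,\rho]\neq0$, and with $\rho\not\equiv d/2$ if
$\beta$ is not half-resonant. Put $U'=\hM[-\ell_0,-\rho]$, and put $V_{-\ell}=0$ if
$A$ is not odd.

Tensor products of two interior summands, or of one with the dual of another, have
exponent $0$ modulo $\ZZ$. So Proposition \ref{prop:formal} and Lemma
\ref{lem:threeterm} give
\begin{align}
(\hM\otimes\hM)[\ell+\ell_0,\ \rho+d/2]&=(V_\ell\otimes U)\oplus(U\otimes V_\ell),
\label{eq:sum}\\
\End(\hM)[\ell_0-\ell,\ \rho-d/2]&=\Hom(V_\ell,U)\oplus\Hom(U',V_{-\ell}).
\label{eq:diff}
\end{align}
If $U'\ne0$, the same holds with $U$ and $U'$ interchanged. We write $\fg'$ also
for its extension to $\hK$.

{\it We claim that $U\subset\fg'v$.} Let $\Omega=\sum X_i\otimes X^i$ be the
Casimir operator of $\fg'$ on $\hM\otimes\hM$. It is horizontal, so it preserves
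the space $W$ in (\ref{eq:sum}). The eigenspace of its largest eigenvalue $\omega$
is the Cartan component, which lies in $\Sym^2\hM$. The projection onto it is a
polynomial in $\Omega$. This projection kills no nonzero pure tensor, since by the
Borel--Weil theorem it is multiplication of sections on the flag variety.

Hence the Cartan component meets $W$ in dimension at least $\dim U$, so it contains
all symmetric tensors of $W$. The operator $\Omega-\omega$ is invertible on
$\Lambda^2\hM$. It therefore maps $v\otimes U$ onto the space of all
$u\otimes v-v\otimes u$, $u\in U$. But this image lies in
$(\fg'v+V_\ell)\otimes\hM$. Since $\fg'v$ is a differential submodule, the claim
follows. In the same way $U'\subset\fg'v$.

Choose $0\ne u\in U$. There is $X\in\fg'$ in the space (\ref{eq:diff}) with $Xv=u$.
If its second component vanishes, $X$ is nilpotent of rank one. Otherwise
$v_-=Xu'$ generates $V_{-\ell}$ for some $u'\in U'$. Choose $X'\in\fg'$ in the
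analogous space, with $X'v=u'$. Both $X$ and $X'$ map
$$V_\ell\longrightarrow U+U'\longrightarrow V_{-\ell}\longrightarrow0$$
and vanish on the other summands. If $[X,X']\ne0$, it is nilpotent of rank one. If
$[X,X']=0$, then $(X+sX')^2v=X^2v+2sv_-+s^2X'^2v$ is nonzero for some $s\in\CC$,
while $X+sX'$ has rank at most $2$.

In every case $\fg'$ contains a nilpotent element with exactly one nontrivial
Jordan block, of size $2$ or $3$. By the Jacobson--Morozov theorem it contains a
conjugate of $\operatorname{diag}(1,0,\dots,0,-1)$. By a theorem of Kostant
\cite[Th.~1.2]{ESDE}, an irreducible semisimple linear Lie algebra containing this
matrix is $\mathfrak{sl}_N$, $\mathfrak{sp}_N$ or $\mathfrak{so}_N$.

Suppose finally that $\fg'\ne\mathfrak{sl}_N$, so that $N\geq3$, and that $A$ is not
odd. The invariant form is a morphism from $\hM\otimes\hM$ to a module of rank one.
The element $X$ has rank one and is skew for this form, so it is proportional to
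$\langle u,\cdot\rangle u$. Thus $\langle u,v\rangle\ne0$. The form then factors
through the summand (\ref{eq:sum}) and has rank at most $2$, a
contradiction.\QED

\begin{example}\rm
Let $A=(1,a_2,\dots,a_n)$ with $1<a_2<\dots<a_n$ and $n\ge2$, and let
$\beta\notin\ZZ$. On a general line parallel to the $x_1$-axis the system is given
by $\sum_{j\ge2}a_jx_j\partial_1^{a_j}+x_1\partial_1-\beta$. This operator has no
finite singular point, and it is the Fourier transform of an irreducible operator
of order one. Its Galois group is therefore connected and irreducible, so $G^0$ is
irreducible. Half-resonance means $\beta\in\frac12+\ZZ$.

The matrix $(1,3,5,6)$ is not odd and contains $3$ and $6$. So $G\supset SL_6$ for
every $\beta\notin\ZZ$. For $A=(1,7)$ and $\beta=-1/2$ the operator is a rescaling
of $\partial^7-x\partial-\frac12$, whose group is $G_2$ \cite[Th.~2.10.5]{ESDE}.
Thus the hypothesis on $\beta$ in Theorem \ref{th:pointed} cannot be omitted.
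\end{example}

\section{Critical values revisited: convenient matrices}\label{sec:convenient}

For convenient $A$ every $\beta$ is non-resonant, every critical vector is
interior, and $\hM$ is the sum of the $N$ lines $V_\ell$.

\begin{theorem}\label{th:convenient}
Let $A$ be indecomposable and convenient, and let $\beta\in\CC^d$ be arbitrary. If
$G^0$ is irreducible, its derived group is $SL_N$, $Sp_N$ or $SO_N$. It is $SL_N$
unless $A$ is odd.
\end{theorem}

The case $N=2$ is trivial, so we assume that $A$ is not $(1,-1)$ up to order.

\subsection{Degeneration of critical vectors}

A {\it positive circuit} is a minimal linearly dependent set whose relation has
positive coefficients. For a set of columns $A_k$, let $L_k$ be the lattice of its
relations and put $f_k=f_{A_k}$.

\begin{lemma}\label{lem:ears}
There are sets of columns
$\emptyset=A_0\subset A_1\subset\dots\subset A_r=A$ such that:
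\begin{enumerate}
\item[(a)] each $A_k$ has a relation with all coefficients positive;
\item[(b)] $L_k/L_{k-1}$ is generated by a vector $u^{(k)}$ which is positive on
$E_k=A_k\setminus A_{k-1}$;
\item[(c)] $m_1\ge3$, where $m_k=\sum_{i\in E_k}u^{(k)}_i$;
\item[(d)] for $k\ge2$ the vector
$\bar a_k=m_k^{-1}\sum_{i\in E_k}u^{(k)}_ia_i\in\QQ A_{k-1}$ is nonzero. In
particular $E_k$ is linearly independent.
\end{enumerate}
\end{lemma}

\Proof Since $A$ has a positive relation, every column lies in a positive circuit.
Suppose all positive circuits were pairs $\{a,-a\}$ . Then $A=-A$, and any other
circuit could be turned into a positive one by changing signs. So all circuits
would be such pairs, and $A=(1,-1)$ by indecomposability. Hence there is a positive
circuit $A_1$ with $m_1\ge3$.

Given $A_{k-1}\neq A$, the other columns have a positive relation modulo
$\QQ A_{k-1}$. So their relations modulo $\QQ A_{k-1}$ are spanned by positive
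circuits. The map $u\mapsto\sum u_ia_i\in\QQ A_{k-1}$ is not zero on these
relations, because $A$ is indecomposable. Take for $E_k$ a positive circuit on
which it is not zero.\QED

Let $\cW_k$ be the set of critical vectors of $f_k$ with support $A_k$. The remarks
of Subsection \ref{sub:critical} apply to it. To pass from $k\geq1$ to $k+1$ we
write $E,u,e,\bar a$ for $E_{k+1},u^{(k+1)},m_{k+1},\bar a_{k+1}$.

Each $\ell\in\cW_{k+1}$ is proportional to $u$ on $E$. Eliminating the new torus
variables, we find that $\ell$ comes from a critical point $y$ of
\begin{equation}\label{eq:eliminate}
f_k+\kappa\,y^{\bar a},\qquad\kappa^e=\prod_{i\in E}(ex_i/u_i)^{u_i},
\end{equation}
with the same critical value, and that $\sum_{i\in E}\ell_i=\kappa y^{\bar a}$.

Fix $i_0\in E$ and expand $\ell$ in Puiseux series in $x_{i_0}$. Call $\ell$ {\it
bounded} if no negative power occurs. In that case (a) shows that the $\ell_i$,
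$i\in A_k$, are units. So $\ell$ reduces at $x_{i_0}=0$ to $(b,0)$ with
$b\in\cW_k$.

Conversely, each $b\in\cW_k$ is nondegenerate. So the bounded vectors over $b$
correspond to the $e$ roots $\lambda$ of
\begin{equation}\label{eq:lambda}
\lambda^e=\kappa^e\prod_{i\in A_k}(b_i/x_i)^{-u_i}.
\end{equation}
The critical value of such a vector is the power series
$c_b(\lambda)=|b|+\lambda+\cdots$, defined as the critical value near $y=1$ of
$\sum_{i\in A_k}b_iy^{a_i}+\lambda y^{\bar a}$. We call $\lambda$ its $(k+1)$-th
{\it parameter}.

Let $\cO\subset\cW_r$ be the set of vectors which stay bounded through all the
successive reductions, and let $\pi_k:\cO\to\cW_k$ be the reduction maps. They
extend additively to the group generated by $\cO$.

Put $m=m_1$. The elements of $\cW_1$ are multiples of $u^{(1)}$, and they differ by
$m$-th roots of unity. We call $|\pi_1\sigma|$ the first parameter of $\sigma$.
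Dividing it by any one of its values, we obtain a surjection
$\varphi:\cO\to\{s:s^m=1\}$. We also view $\varphi$ as a function on each
$\pi_k\cO$.

\subsection{Parallelograms}

\begin{lemma}\label{lem:resonance}
Let $\ell,\ell'\in\cW_{k+1}$ and $\gamma=\ell\pm\ell'$. Let $\nu$ be a valuation,
trivial on $\CC$, for which $\gamma$ is bounded and $\ell$ is not. Then
$\nu(\sum_{i\in I}\gamma_i)>0$ for some $I\subset A_{k+1}$ not contained in $E$.
\end{lemma}

\Proof Let $I$ be the set where $\nu(\ell_i)$ is minimal, and let $\varpi$ be one
of the corresponding $\ell_i$. Denote residues by a bar, and put
$\ell^0=\overline{\ell/\varpi}$. This is a relation with support $I$, so
$I\not\subset E$.

Let $w\in L_{k+1}$ be supported in $I$. Since $\ell^w=\ell'^w$, the product
$\prod_{i\in I}(1-\gamma_i/\ell_i)^{w_i}$ is $\pm1$. Its residue is $1$, so it
equals $1$. The term of order $\varpi^{-1}$ gives
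$\sum_{i\in I}w_i\bar\gamma_i/\ell^0_i=0$. By linearity we may take $w=\ell^0$.\QED

\begin{lemma}\label{lem:good}
Let $\sigma,\tau\in\cO$ with $\varphi(\sigma)\ne\pm\varphi(\tau)$, and let
$\epsilon=\pm1$. If $\sigma'+\epsilon\tau'=\sigma+\epsilon\tau$ with
$\sigma',\tau'\in\cW_r$, then $\sigma',\tau'\in\cO$ and
$\{\varphi(\sigma'),\epsilon\varphi(\tau')\}=
\{\varphi(\sigma),\epsilon\varphi(\tau)\}$.
\end{lemma}

\Proof Put $\gamma^k=\pi_k(\sigma+\epsilon\tau)$. We first show by induction that
\begin{equation}\label{eq:subsum}
\sum_{i\in I}\gamma^k_i\ne0\qquad\text{for every nonempty }I\subset A_k.
\end{equation}
For $k=1$, the vector $\gamma^1$ is a nonzero multiple of $u^{(1)}$. At level
$k+1$, if $I\not\subset E$ it suffices to reduce to level $k$.

Suppose that the sum vanishes for some $I\subset E$. Then $\gamma^{k+1}$ vanishes
on $E$, so $|\gamma^{k+1}|$ does not depend on $x_{i_0}$. Neither does
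$\gamma^{k+1}$, which therefore equals $(\gamma^k,0)$. On the other hand
$(\pi_{k+1}\sigma)_{i_0}$ is a nonconstant algebraic function of $x_{i_0}$. It has a
pole at some valuation which is trivial on the field of the other variables. Lemma
\ref{lem:resonance} now contradicts (\ref{eq:subsum}) at level $k$.

Apply Lemma \ref{lem:resonance} at $x_{i_0}=0$, for $k=r-1,\dots,1$. By
(\ref{eq:subsum}), $\sigma'$ and $\tau'$ are bounded at each step. The last
assertion holds because a nonzero sum of two complex numbers of modulus one
determines them up to order.\QED

The next lemma deals with the parallelograms which collapse under one reduction.
Fix a primitive $m$-th root of unity $\zeta$.

\begin{lemma}\label{lem:common}
Let $1\le k<r$. Let $\cB\subset\pi_k\cO$ contain all $b$ with $\varphi(b)=\zeta$
and some $b$ with $\varphi(b)=1$. Suppose that for each $b\in\cB$ there are a root
$\lambda_b$ of (\ref{eq:lambda}) and a root of unity $\omega_b$ such that
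$$c_b(\lambda_b)-c_b(\omega_b\lambda_b)$$
is nonzero and independent of $b$. Then $\omega_b=-1$ for all $b\in\cB$, and
$e\ge3$.
\end{lemma}

\Proof For each $j\le k$, the set $\cB$ contains a pair $b,b'$ with the same image
at level $j-1$ (no condition if $j=1$) whose $j$-th parameters differ by a
primitive $m_j$-th root of unity. We call it a $j$-pair.

{\it Step 1: an expansion.} Let $l$ be minimal with $\bar a\in\QQ A_l$. Write
$$\bar a=a''+\sum_{i\in E_l}w_ia_i,\qquad a''\in\QQ A_{l-1},\qquad\sum_i w_i=0 .$$
The vector $w$ is unique and nonzero, so $m_l\ge2$. Put $a'=\bar a_l$ if $l\geq2$,
and $u'=u^{(l)}$.

For $j>l$ the term $\kappa y^{\bar a}$ does not involve the torus variables added
at level $j$. By (\ref{eq:eliminate}), the coefficients of the powers of $\kappa$
in $c_b(\lambda_b)$ are bounded at these levels, and reduce to the analogous
coefficients at level $l$. So we may compute at level $l$.

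Let $X$ be the $l$-th parameter of $b$, and translate the critical point of
$f_{l-1}$ to $y=1$. Eliminating the variables of level $l$ from
$f_l+\kappa y^{\bar a}$ leaves $f_{l-1}+g(Xy^{a'},Yy^{a''})$. Here $Y$ is a multiple
of $\kappa$, determined by $\pi_{l-1}b$ up to a root of unity, and $g(X,Y)$ is the
critical value near $s=0$ of
$$\frac X{m_l}\sum_{i\in E_l} u'_ie^{s_i}+Ye^{w\cdot s}
\qquad\text{on the hyperplane }\sum_{i\in E_l} u'_is_i=0 .$$
Put $p_0=\sum w_i^2/u'_i>0$. Taylor expansion gives
$$g=X+Y-\frac p2\frac{Y^2}X+q\frac{Y^3}{X^2}+\cdots,\qquad p=m_lp_0,\qquad
q=m_l^2\Big(\frac{p_0^2}2-\frac16\sum\frac{w_i^3}{u_i'^2}\Big).$$

Let $Q$ be the inverse of the Hessian of $f_{l-1}$ in logarithmic coordinates. Put
$Q'=Q(a',a')$, $Q''=Q(a'',a'')$ and $R=Q(a',a'')$. Up to terms of degree at least
$3$ in $(X,Y)$, the critical value is a constant plus $g-\frac12Q(\xi,\xi)$, where
$\xi=Xg_Xa'+Yg_Ya''$. So the coefficient $G_i(X)$ of $Y^i$ is
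\begin{align*}
G_1&=1-RX+\cdots,\\
G_2&=-\frac p{2X}-\frac12\,(pQ'+Q''-2pR)+\cdots,\\
G_3&=\frac q{X^2}+\frac1X\Big(2qQ'+pQ''-\big(3q+\tfrac p2\big)R\Big)+\cdots .
\end{align*}
For $l=1$ there is no variable left, and each $G_i$ reduces to its first term.

For $l\ge2$, the vector $\pi_{l-1}b$ is a generic point of $L_{l-1}\otimes\CC$. This
space contains positive vectors, at which $Q$ is positive definite, and $a'\ne0$.
Hence
\begin{equation}\label{eq:positive}
sQ'+s'Q''\ne0\qquad\text{for all real }s,s'>0 .
\end{equation}

Take an $l$-pair $b,b'$, with parameters $X$ and $\theta X$; for $l=1$ we take
$\theta=\zeta$. The hypothesis gives
\begin{equation}\label{eq:compare}
(1-\omega_b^i)\,Y_b^i\,G_i(X)=(1-\omega_{b'}^i)\,Y_{b'}^i\,G_i(\theta X)
\qquad(i\ge1),
\end{equation}
where $Y_{b'}/Y_b$ is a root of unity and $\omega_b,\omega_{b'}\ne1$.

{\it Step 2: $\omega_b=-1$.} Let $l\ge2$. If $\omega_b^i\ne1$, then
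(\ref{eq:compare}) shows that $G_i$ cannot have two consecutive nonzero
coefficients, since $\theta\neq1$. For $i=1$ this gives $R=0$. For $i=2$, together
with (\ref{eq:positive}), it gives $\omega_b=-1$.

If $l=1$, the cases $i=1,2$ give
$$\zeta\,\frac{1+\omega_b}{1-\omega_b}=\frac{1+\omega_{b'}}{1-\omega_{b'}} .$$
Both fractions are purely imaginary and $\zeta$ is not real, so again
$\omega_b=-1$.

In either case the common series has no term in $\kappa^2$. As $G_2\ne0$, we get
$\omega_b=-1$ for every $b\in\cB$. The term in $\kappa$ then shows that $\lambda_b$
is independent of $b$.

{\it Step 3: $ew$ is an integer vector.} By (\ref{eq:lambda}),
$\prod_{i\in A_k}b_i^{u_i}$ is independent of $b\in\cB$. We are free to change $u$
by an element of $L_k$.

Suppose that $u$ has sum zero on each of $E_{j+1},\dots,E_k$. Then the product
reduces to a constant times $\prod_{i\in A_j}(\pi_jb)_i^{u_i}$. The leading term of
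this is a function of $\pi_{j-1}b$ times the $j$-th parameter raised to the power
$\sum_{i\in E_j}u_i$. A $j$-pair shows that $m_j$ divides this sum. Subtracting a
multiple of $u^{(j)}$, we make the sum zero. By descending induction, $u$ has sum
zero on every $E_j$ with $j\le k$.

Now $e\bar a=-\sum_{i\in A_k}u_ia_i$ lies in $\QQ A_l$. For $j=k,\dots,l+1$ in turn,
the restriction of $u$ to $E_j$ is proportional to that of $u^{(j)}$, hence zero.
So $ew=-u|_{E_l}$.

{\it Step 4.} Suppose $e\le2$. Then every nonzero $w_i$ has $|w_i|\ge\frac12$, so
$|w_i|/u_i'\le2p_0$. This gives $\sum w_i^3/u_i'^2\le2p_0^2$ and $q>0$. If $l\ge2$,
then $G_3$ has two consecutive nonzero coefficients by (\ref{eq:positive}), which
contradicts (\ref{eq:compare}). If $l=1$, then (\ref{eq:compare}) for $i=1,3$ gives
$\zeta^2=1$, which contradicts $m\ge3$.\QED

\subsection{The Galois group}

Assume that $G^0$ is irreducible. The differential submodule
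$\fg'\otimes\hK$ of $\End(\hM)$ is graded by the differences $\ell'-\ell$. So for
every $\QQ$-linear map $\psi:\bar K\to\QQ$, the matrix
$\operatorname{diag}(\psi(|\ell|))$ normalizes it, and lies in it up to a scalar.
For suitable $\psi$ the entries are distinct. Hence the diagonal elements of
$\fg'\otimes\hK$ form a Cartan subalgebra, with weight spaces $V_\ell$.

We identify the weights with the elements of $\cW_r$. By the preceding remark,
every integer relation between weights with coefficient sum zero also holds between
the corresponding vectors.

The group $\operatorname{Gal}(\bar K/K)$ preserves $\fg'\otimes\hK$ and permutes the
weights transitively. So all weights have the same length, and the representation
is minuscule: the weights form one Weyl orbit, and
$\langle\sigma,\alpha^\vee\rangle\in\{0,\pm1\}$ for every weight $\sigma$ and root
$\alpha$ \cite[Ch.~VIII, \S7.3]{Bou}.

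\begin{lemma}\label{lem:minuscule}
For any weights $\sigma$ and $\tau$, the difference $\sigma-\tau$ is a sum of roots
$\delta$ such that $\sigma-\delta$ and $\tau+\delta$ are weights.
\end{lemma}

\Proof Distinct conjugate weights lie in no common closed chamber. So there is a
root $\delta$ with $\langle\sigma,\delta^\vee\rangle=1$ and
$\langle\tau,\delta^\vee\rangle=-1$. The weight $\sigma-\delta$ is closer to $\tau$
than $\sigma$ is. By induction $\sigma-\delta-\tau=\sum\delta_i$, with
$\langle\sigma-\delta,\delta_i^\vee\rangle=1$ and
$\langle\tau,\delta_i^\vee\rangle=-1$. Since $\sigma$ and $\tau+\delta$ are weights,
$\langle\delta,\delta_i^\vee\rangle$ is both $\le0$ and $\ge0$. Hence
$\langle\sigma,\delta_i^\vee\rangle=1$.\QED

A {\it realization} of a root $\alpha$ is a pair of weights
$(\sigma,\sigma-\alpha)$, with {\it source} $\sigma$. Its {\it type} is
$(\varphi(\sigma),\varphi(\sigma-\alpha))$ when both weights are in $\cO$. Call
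$\alpha$ {\it good} if it has a realization of type $(1,\zeta)$, and call the
sources of such realizations {\it principal}. By Lemma \ref{lem:good}, every
realization of a good root has type $(1,\zeta)$ or $(-\zeta,-1)$.

Let $\sigma,\tau\in\cO$ with $\varphi(\sigma)=1$ and $\varphi(\tau)=\zeta$. Some root
$\delta$ given by Lemma \ref{lem:minuscule} has $\varphi(\delta)\ne0$. Apply Lemma
\ref{lem:good} to $(\sigma-\delta)+(\tau+\delta)=\sigma+\tau$. We obtain:
\begin{equation}\label{eq:existence}
\text{$\sigma$ and $\tau+\delta$ are principal sources of a good root $\delta$.}
\end{equation}

\begin{proposition}\label{prop:unique}
A good root has only one principal source.
\end{proposition}

\Proof We prove by induction on $k$ that the principal sources of any good root
have the same image under $\pi_k$. This is clear for $k=1$. Assume it for some
$k<r$.

Say that a root $\eta$ is {\it flat at} $\sigma$ if $\sigma$ and $\sigma-\eta$ are
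principal sources of one good root. Then $\pi_k\eta=0$.

(A) {\it If $\sigma$ and $\sigma'$ are principal sources of a good root $\alpha$,
then $\sigma-\sigma'$ is a sum of roots flat at $\sigma$.} Indeed, let $\eta$ be
one of the roots of Lemma \ref{lem:minuscule}. The pairings of $\sigma-\eta$ and
$\sigma'+\eta$ with $\alpha^\vee$ add up to $2$, so both are sources of $\alpha$.
Their values under $\varphi$ add up to $2$, so both are principal.

(B) {\it Let $\eta$ be flat at $\sigma$, and let $\tau\in\cO$ with
$\varphi(\tau)=\zeta$. Then there is $\tau'\in\cO$ such that $\tau'-\eta\in\cO$ and
$\tau'-\tau$ is an integer combination of roots flat at $\sigma$.}

To see this, take $\delta$ as in (\ref{eq:existence}) and put
$\tau_1=\sigma-\delta$. By (A), $\tau_1-\tau=\sigma-(\tau+\delta)$ is a sum of roots
fl at $\sigma$. If $\langle\tau_1,\eta^\vee\rangle=1$, then
$(\sigma-\eta,\tau_1-\eta)$ realizes $\delta$, and we take $\tau'=\tau_1$.

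Otherwise $\langle\delta,\eta^\vee\rangle>0$. Let $\alpha$ be a good root with
principal sources $\sigma$ and $\sigma-\eta$, and put $\tau'=\sigma-\alpha$. Both
$\tau'$ and $\tau'-\eta$ are in $\cO$, with value $\zeta$. This value is neither $1$
nor $-\zeta$, so $\tau'$ is not a source of $\delta$. Therefore
$\langle\tau'-\eta,\delta^\vee\rangle=-1$, and $\tau'-\eta+\delta$ is a principal
source of $\delta$. By (A), $\tau_1-\tau'+\eta$ is a sum of roots flat at $\sigma$.
This proves (B).

Suppose now that the assertion fails at level $k+1$. By (A) there is a root $\eta$,
flat at some $\sigma$, with $\pi_{k+1}\eta\ne0$. Denote the $(k+1)$-th parameter by
$\lambda(\cdot)$. It is the term of lowest positive order in the critical value, so
it extends additively.

The weights $\sigma$ and $\sigma-\eta$ lie over the same element of $\cW_k$. In (B),
the weights $\tau'$ and $\tau'-\eta$ both lie over $\pi_k\tau$. So $|\pi_{k+1}\eta|$
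has the form $c_b(\lambda_b)-c_b(\omega_b\lambda_b)$ for $b=\pi_k\sigma$ and for
every $b\in\pi_k\cO$ with $\varphi(b)=\zeta$. Lemma \ref{lem:common} gives $e\ge3$
and $\lambda(\eta)=2\lambda(\sigma)=2\lambda(\tau')$.

This applies to every root flat at $\sigma$ which is not killed by $\pi_{k+1}$. So
$\lambda$ takes values in $\{0,2\lambda(\sigma)\}$ on the roots flat at $\sigma$. By
(B), $\lambda(\tau)\in\ZZ\lambda(\sigma)$ for every $\tau\in\cO$ with
$\varphi(\tau)=\zeta$. But $\lambda(\tau)$ can be multiplied by any $e$-th root of
unity. Hence $e\le2$, a contradiction.\QED

{\it Proof of Theorem \ref{th:convenient}}\/. By (\ref{eq:existence}) there is a
good root $\alpha$. Apply Proposition \ref{prop:unique} to $\alpha$ and, if $m$ is
even, to $-\alpha$ with $\varphi$ replaced by $-\varphi$. We see that $\alpha$ has
at most two realizations, and that if it has two they are of different types.

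Our representation is a tensor product of minuscule representations of simple
factors. The number of realizations of a root in such a factor is given by the
following table \cite[Ch.~VIII, \S7.3]{Bou}.
\begin{center}
\begin{tabular}{ll}
$\mathfrak{sl}_k$, $\Lambda^p$ & $\binom{k-2}{p-1}$\\
$\mathfrak{sp}_{2k}$, standard & $1$ (long root), $2$ (short root)\\
$\mathfrak{so}_{2k}$, standard & $2$\\
$\mathfrak{so}_{2k}$, half-spin & $2^{k-3}$\\
$\mathfrak{so}_{2k+1}$, spin & $2^{k-2}$ (long root), $2^{k-1}$ (short root)\\
$E_6$, $E_7$ & $6$, $12$
\end{tabular}
\end{center}
This number must be multiplied by the dimensions of the other factors. So $\fg'$ is
$\mathfrak{sl}_N$, $\mathfrak{sp}_N$ or $\mathfrak{so}_N$, except possibly in two
cases: the spin representation of $\mathfrak{so}_7$, and a product
$V_1\otimes\CC^2$ in which $\alpha$ has one realization in $V_1$.

In both cases the two sources of $\alpha$ differ by a root $\eta$ which is
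orthogonal to no weight, and $\eta$ has a realization of type $(1,-\zeta)$. By Lemma
\ref{lem:good}, every weight is in $\cO$ and has value $\pm1$ or $\pm\zeta$. Thus
$m=4$, and $-\zeta$ is again a primitive root. So $\eta$ has at most two
realizations. This forces $N=4$ and
$\fg'=\mathfrak{sl}_2\oplus\mathfrak{sl}_2=\mathfrak{so}_4$.

It remains to show that $A$ is odd when $\fg'\ne\mathfrak{sl}_N$. Each weight
$\sigma$ then has an opposite weight $\sigma^*$, and the vector
$\gamma=\sigma+\sigma^*$ does not depend on $\sigma$. It suffices to prove that
$\gamma=0$.

Take $\sigma\in\cO$ and normalize $\varphi(\sigma)=1$. There is a realization
$(\sigma,\tau)$ of type $(1,\zeta)$, and $(\tau^*,\sigma^*)$ realizes the same root.
So $\sigma^*\in\cO$, and $\varphi(\sigma^*)$ is $\zeta$ or $-1$. If it were $\zeta$,
Lemma \ref{lem:good} would give every weight the value $1$ or $\zeta$, contrary to
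$m\ge3$. Hence $\pi_1\gamma=0$.

Suppose that $\pi_k\gamma=0$ and $\pi_{k+1}\gamma\ne0$. We have
$c_{-b}(\lambda)=-c_b(-\lambda)$. So for every $\sigma\in\cO$, with $b=\pi_k\sigma$
and $\lambda=\lambda(\sigma)$,
$$|\pi_{k+1}\gamma|=c_b(\lambda)-c_b(\omega\lambda),\qquad
\omega=-\lambda(\sigma^*)/\lambda .$$
By (\ref{eq:lambda}), $\omega$ is a root of unity. Lemma \ref{lem:common} gives
$e\ge3$ and $\omega=-1$. But then $\lambda(\sigma)$ is independent of $\sigma$, so
$e=1$. This contradiction shows that $\gamma=0$.\QED

\begin{corollary}\label{cor:fano}
Let $Z$ be a smooth toric Fano variety of dimension $d$ which is not a product of
toric varieties of smaller dimension, and let $N=\dim H^*(Z)$. The derived group of
the identity component of the Galois group of its small quantum connection is
\begin{itemize}
\item $SL_N$ if the Fano index is odd;
\item $Sp_N$ if the Fano index is even and $d$ is odd;
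\item $SO_N$ if the Fano index and $d$ are both even.
\end{itemize}
\end{corollary}

\Proof The primitive generators of the rays form an indecomposable convenient
matrix $A$, which is odd exactly when the index is even. By the toric mirror
theorem \cite{Giv,RS}, the pullback of the quantum connection to $(\CC^*)^n$ is
$M_A(0)$.

The local monodromies at the large radius limit are unipotent, so they lie in
$G^0$. Their logarithms are the cup products with divisor classes, under which
$H^*(Z)$ is indecomposable. As $G^0$ is reductive, it is irreducible, and Theorem
\ref{th:convenient} applies.

If the index is even, quantum multiplication by a divisor reverses the parity of
the complex degree. The form
$(\xi,\xi')\mapsto\int_Z(-1)^{\deg\xi}\,\xi\,\xi'$ is then flat, and it is
$(-1)^d$-symmetric.\QED

\end{document}
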